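\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\del}{\partial}
\newcommand{\delb}{{\bar \partial}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\Hom}{\mathrm{Hom}}
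\newcommand{\End}{\mathrm{End}}

\title{Complex structures on blow-ups of almost complex six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed almost complex manifold of real dimension six, whatever its fundamental group, admits a complex structure after two blow-ups along embedded surfaces. This answers Yau's existence problem in dimension six up to blow-ups. The complex structures come from a gluing construction on surface bundles over $4$-manifolds, followed by surgery along holomorphic curves.
\end{abstract}

\maketitle

\section{Introduction}

In real dimension four, a complex structure restricts the topology of a closed manifold far more than an almost complex structure does. In dimension six and higher no such restriction has been found, and Yau asked whether every closed almost complex manifold is then complex \cite[Problem 52]{Ya}. The search for a restriction is one motivation for Wilson's harmonic theory of Hermitian manifolds \cite{Wi}. In the other direction, complex structures have recently been constructed on $S^6$ \cite{Al,En}, on $S^2\times S^4$ \cite{GFL} and on $T^2\times S^4$ \cite{GTY}, by methods particular to these manifolds.

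This paper shows that in dimension six the answer to Yau's question is positive up to blow-ups. Let $\La$ be a closed oriented real surface embedded in an oriented $6$-manifold $M$, with a complex structure on its oriented normal bundle. The blow-up $\Bl_\La M$ is formed by replacing each normal fiber with its blow-up at the origin. We prove in Theorem \ref{main} that \emph{a closed connected oriented $6$-manifold is almost complex if and only if it admits a complex structure after two successive blow-ups along connected surfaces}. There is no hypothesis on the fundamental group. So any topological obstruction to complex structures on almost complex $6$-manifolds must be one that blowing up can destroy.

The analogous statement in dimension four is false: $\CC\PP^2\#\,2(S^1\times S^3)$ is almost complex, but no compact complex surface has free fundamental group of rank two. We stress that our blow-ups are operations on smooth manifolds. The exceptional sets are not claimed to be holomorphic, and we do not decide whether $M$ itself is complex.

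The proof has two halves. First, $M$ is replaced by a surface bundle over a $4$-manifold. When the base is very large, the bundle has a nearly integrable almost complex structure. We cancel the Nijenhuis tensor by cutting out many fibers and inserting pieces built from quotients of $SL_2(\CC)$. Second, we show that the resulting threefold is covered by rational curves. This gives enough holomorphic curves to carry out surgery on circles and $2$-spheres in the complex category, and Kreck's classification \cite{Kr} identifies the outcome.

The closest earlier result is Taubes' theorem \cite{Ta} that every closed oriented $4$-manifold is anti-self-dual after enough blow-ups, which makes its twistor space complex. We follow his strategy of cancelling an obstruction with many small insertions, using gluing analysis in the style of \cite{DF,KS}. Our flat model goes back to Blanchard and Sommese \cite{Bla,So}. The compactified quotients of $SL_2(\CC)$ are of the kind studied by Guillot \cite{Gu}, and the simplest of our surgeries is the conifold transition \cite{Fr}. Proposition \ref{runge} is a local form of Gournay's Runge theorem \cite{Go}, and is related to the smoothing of combs \cite{Ko}. The surface bundles are supplied by a theorem of Galatius and Randal-Williams \cite{GRW}. On the symplectic side, Fine and Panov \cite{FP} showed that every closed oriented even-dimensional manifold receives a map of positive degree from a symplectic one.

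\section{Rational Curves}

Fix a closed connected manifold $M$. Each complex threefold $X$ below comes with a continuous map to $M$. A map into $X$ is \emph{null} if it becomes null-homotopic in $M$. We write $T$ for the holomorphic tangent bundle. A holomorphic map $f:\PP^1\to X$ is \emph{free} if $f^*T$ is globally generated, and \emph{very free} if $f^*T$ is ample.

Call $x\in X$ \emph{good} if $T_xX$ is spanned by the vectors $f'(0)$, where $f$ is free and null and $f(0)=x$. If $f'(0)\neq0$, a general two-parameter deformation of such an $f$ is a holomorphic map
\[
\Psi:\PP^1\times \{y\in\CC^2: |y|<1\}\longrightarrow X
\]
which restricts to a chart $(t,y)$ around $x$. The curves $\Psi(\cdot,y)$ are free and null, and we call them \emph{teeth}. The set $U$ of good points is therefore open, and near each good point the fields $\del/\del t$ of three such charts form a frame.

\begin{prop}\label{runge}
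Let $S$ be a compact connected Riemann surface, $A$ an effective divisor on $S$, and $u:S\to X$ a smooth map which is holomorphic near $A$. Suppose $u^{-1}(U)$ is non-empty and contains the support of $\delb u$. Then there is a holomorphic map $f:S\to X$ with
\[
f|_A=u|_A \qquad\text{and}\qquad H^1(S,f^*T(-A))=0,
\]
which up to homotopy is $u$ with finitely many teeth attached.
\end{prop}

\begin{proof}
Write $\delb u$ as a finite sum $\sum\psi_k\,\zeta_k(u)$. Here $\zeta_k$ is the field $\del/\del t$ of a chart as above, and $\psi_k$ is a $(0,1)$-form with compact support in a coordinate disc of $S\setminus A$ that $u$ maps into this chart. We study the equation
\begin{equation}\label{eq:cr}
\delb v=\sum\psi_k\,\zeta_k(v)
\end{equation}
for maps $v$ near $u$ with $v|_A=u|_A$. Averaging holomorphic charts of $X$ with a partition of unity on $S$ parametrizes a neighborhood of the graph of $u$ by $u^*T$. The parametrization is holomorphic on each fiber, and holomorphic near $A$. Then \eqref{eq:cr} is a semilinear Cauchy--Riemann equation for a section $\xi$ of $u^*T(-A)$.

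By unique continuation, the cokernel of the linearization at $\xi=0$ is spanned by forms supported in any given disc $S_0$. Choose $S_0\subset u^{-1}(U)\setminus A$ so small that three fields $\zeta_k$ form a frame over it. Add each of these to the sum twice, with opposite coefficients equal to $\pm d\bar z$ near $\overline{S_0}$. Let the coefficients of one copy vary by a parameter $c$ in a suitable finite dimensional space $\cC$ of forms supported in $S_0$. Then the linearization $L:W^{1,4}\oplus\cC\to L^4$ has a bounded right inverse $R$, and $R$ is compact as a map into $C^0\oplus\cC$.

For each large $n$, tile the coordinate disc of $\psi_k$ by squares of side $1/n$. In each square choose a disc $S_j$ with center $z_j$ and radius comparable to $1/n$, so that all the discs, for all $k$, are disjoint. Let $\chi_j$ be a rescaled radial cutoff function on $S_j$, equal to $1$ near $z_j$. Let
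\[
\psi_k^n=\sum_j a_j\,\frac{\delb\chi_j}{z-z_j}
\]
have the same integral as $\psi_k$ over each square. These forms are uniformly bounded, depend affinely on $c$, and converge weakly to $\psi_k$.

With $\psi_k^n$ in place of $\psi_k$, equation \eqref{eq:cr} is solved by any fixed point $x=(\xi,c)$ of a map $x\mapsto R(Q(x)+Q_n(x))$. Here $\|Q(x)\|_{L^\infty}\leq C\|x\|_{C^0}^2$, and $Q_n$ collects the terms containing $\psi_k^n-\psi_k$. The set
\[
\{\|x\|_{C^0}\leq\eta,\ \|x\|_{W^{1,4}}\leq C'\}
\]
is convex and compact in $C^0$. On it, $Q_n$ is bounded and tends weakly to zero uniformly, so $RQ_n\to0$ uniformly in $C^0$. For $C'$ large, $\eta$ small and $n$ large, Schauder's theorem gives a fixed point, and we may let $\eta\to 0$ as $n\to\infty$. The linearization at this solution is $L+L_n$, where $L_n$ has order zero and bounded coefficients that tend weakly to zero. Hence $(RL_n)^2\to0$ in operator norm on $C^0\oplus\cC$, and $L+L_n$ is onto for large $n$.

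Let $v$ be the solution. It is holomorphic off the discs $S_j$. On $S_j$ write $v=\Psi(t,y)$, and set
\[
f=\Psi\Big(t-\frac{a_j\chi_j}{z-z_j},\ y\Big).
\]
By \eqref{eq:cr}, the first argument is meromorphic and the second is holomorphic. Setting $f=v$ elsewhere gives a holomorphic map, with one tooth for each nonzero $a_j$.

Finally, every class in $H^1(f^*T(-A))$ has a representative $\alpha$ supported away from the discs $S_j$. Solve $(L+L_n)(\dot\xi,\dot c)=\alpha$ and differentiate the formula for $f$. Those $a_j$ which depend on $c$ are nonzero, so the derivative is a section of $f^*T(-A)$ without poles, and its $\delb$ is $\alpha$.
\end{proof}

We may make $u$ constant near further points of $u^{-1}(U)$ and enlarge $A$. So we can also arrange that $H^1(f^*T\otimes\cV(-p-q))=0$ for any given vector bundle $\cV$ and all $p,q\in S$. The usual dimension count then applies to a general deformation of $f$ fixing $f|_A$. Away from $A$ it misses any given curve and is transverse to any given smooth divisor, and it is an embedding if $u|_A$ is one. We use this without further comment.

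\begin{cor}\label{cor:curves}
\begin{enumerate}
\item If $u:\PP^1\to X$ is null and satisfies the hypotheses of Proposition \ref{runge}, then its image consists of good points.
\item Suppose $U$ contains one side of a real hypersurface near a point $x$ of it, and that the Levi form has an eigenvalue making this side pseudoconcave at $x$. Then $x$ is good.
\item If all points of $X$ are good, the same holds for the blow-up of $X$ along a smooth compact curve.
\item Suppose $X$ is connected and all its points are good. Let $C\subset X$ be a smooth compact curve, and $\nu$ a rank two bundle on $C$ with $\Hom(\nu,N_C)$ globally generated. Then there is a smooth connected curve $\La$ with $H^1(N_\La)=0$ such that the strict transform of $C$ in $\Bl_\La X$ has normal bundle $\nu$. Up to teeth, $\La$ can be taken in any given homotopy class of maps from a closed connected oriented surface.
\end{enumerate}
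\end{cor}

\begin{proof}
(1) If $u(z)\notin U$, then $u$ is holomorphic near $z$. Taking $A=2z$ gives a very free null curve through $u(z)$. Its deformations through this point have derivatives filling an open set, so $u(z)\in U$ after all.

(2) There is a small holomorphic disc centered at $x$ and otherwise lying on the given side. Close it up by a smooth disc in a half-ball on that side, and apply (1).

(3) Through a point off the center there are very free null curves missing the center, so these points remain good. For a point of the exceptional divisor, use the proposition to find a null rational curve with the corresponding $1$-jet, and apply (1) to its lift.

(4) A general homomorphism $\nu\to N_C$ has a determinant with simple zeros, and has rank one at those zeros. Choose $\La$ to meet $C$ exactly at these points, with tangent line projecting onto the image of $\nu$. The normal bundle of the strict transform is the sheaf of sections of $N_C$ whose values at these points lie in these lines, and that sheaf is $\nu$.
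\end{proof}

Call a compact threefold \emph{flexible} if all its points are good and $H^2(X,T)=0$. Then $H^3(X,T)=0$ also, since a section of $K_X\otimes\Omega^1$ vanishes on every very free curve. For example, $\PP^3$ with the constant map to $M$ is flexible. Blowing up a curve $\La$ with $H^1(N_\La)=0$ preserves flexibility, because the derived direct image of the new tangent sheaf is the kernel of $T\to N_\La$.

\section{Caps}

Let $\nu$ be a Hermitian holomorphic bundle of rank two over a compact curve $C$. We use the same letter for its total space. Let $r$ be the norm, $\nu^\times$ the complement of the zero section, and $\overline\nu=\nu\cup\PP(\nu)$ the projective completion. Give $\nu^\times$ a $\CC^*$-invariant Hermitian metric, so that it is a cylinder with axial coordinate $\log r$. Unless stated otherwise, $O(r^a)$ refers to this metric and includes all derivatives. We write $\cA^q$ for the $T$-valued $(0,q)$-forms, and describe almost complex structures near a given one by Beltrami forms $\mu\in\cA^1$. Fix a cutoff function $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$.

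We construct threefolds that look like $\nu$ near infinity. Let $V=V'=\CC^2$ and
\[
Q=\{[A:\tau] \,:\, A\in\Hom(V',V),\ \det A=\tau^2\}.
\]
This quadric is the union of $SL_2(\CC)$ and $Q_\infty=\{\tau=0\}=\PP(V)\times\PP(V'^*)$. Let $\Si$ be a curve of genus $g\geq2$, uniformized by a group $\Gamma\subset SL_2(\RR)$ isomorphic to $\pi_1\Si$. Let $E$ be the flat bundle of an irreducible representation $\Gamma\to SU(2)$. Then $\Gamma$ acts on both $V$ and $V'$, and preserves
\[
\Omega=Q\setminus(\RR\PP^1\times\PP(V'^*)).
\]
The map $[A:\tau]\mapsto[A]$ is a double cover of $\PP^3$, the twistor space of $S^4$, and $\Omega$ is the part lying over $S^4\setminus S^1$. This open set is conformal to $\HH^2\times S^2$, with curvatures $-1$ and $1$. Hence $Y_0=\Omega/\Gamma$ is a compact threefold with a smooth map to $\Si$. It is a branched double cover of the twistor space $Z$ of the scalar-flat, conformally flat manifold $(\HH^2\times S^2)/\Gamma$.

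The divisor $Q_\infty$ gives two ruled surfaces $D_\pm\subset Y_0$, lying over $\Si_+=\Si$ and its conjugate $\Si_-$. Since $SL_2(\CC)$ is asymptotic to the cone of rank one matrices, $D_\pm$ with its normal bundle is the divisor at infinity of $K_{\Si_\pm}^{1/2}\otimes E$.

Let $D$ be either $D_+$ or $D_+\cup D_-$, and let $C$ be its base curve. Choose a reduced divisor $P$ of degree at least $2g-1$ on each component of $C$. Let $Y$ be the blow-up of $Y_0$ along the rulings of $D$ over $P$, and write $D$ again for the strict transform. It is now the divisor at infinity of
\[
\nu=K_C^{1/2}(P)\otimes E .
\]
We call $W=Y\setminus D$ a \emph{one-ended} or \emph{two-ended cap} for $\nu$. We also allow the \emph{conifold cap} $W=SL_2(\CC)$, for which $Y=Y_0=Q$, $D=Q_\infty$, $C=\PP^1$, $\nu=\cO(-1)^{2}$, and $\Gamma$ and $P$ are trivial. The map from $Y$ to $M$ will always be constant or factor through $\Si$, so every sphere in $Y$ is null.

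\begin{prop}\label{caps}
Every cap has the following properties.
\begin{enumerate}
\item $H^q(Y,T(-\log D)(-2D))=0$ for $q=2,3$.
\item The ends of $W$ can be identified with a region $\{r\geq r_0\}$ of $\nu$ so that the Beltrami form is $\mu_W=h+O(r^{-3})$. Here $h$ is a closed form on $\nu^\times$, homogeneous of degree $-2$ under $\CC^*$. There is a section $s$ of $\det\nu\otimes T_C$ with divisor $2P$ such that $e=\delb\chi(r)\wedge h$ satisfies
\begin{equation}\label{eq:source}
\int_\nu e\wedge\psi=\int_C\langle s,\psi\rangle
\end{equation}
for every closed $(0,1)$-form $\psi$ on $\nu$ with values in $K_\nu\otimes\Omega^1$.
\item All points of $Y$ are good. In a one-ended cap, the points of $Y_0\setminus D_+\subset W$ are good already as points of $W$.
\item $\pi_1W=\Gamma$, and each end induces an isomorphism on $\pi_1$. For one-ended and two-ended caps, $\Td(Y)=2-2g$.
\end{enumerate}
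\end{prop}

Rescaling the identification in (2) multiplies $h$ and $s$ by any desired nonzero constant.

\begin{proof}
Write $A=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\CC)$. Then $z=a/c$, $m=d/c$ and $y=1/c$ extend to local coordinates on $Q$, in which $Q_\infty=\{y=0\}$. Let $D_0\subset Y_0$ be the whole divisor coming from $Q_\infty$.

(3) A line of $Q$ not contained in $Q_\infty$ is free and meets $Q_\infty$ once. It lies in $\Omega$ if this intersection point does. At each point of $\Omega$, the directions of such lines fill an open part of a smooth conic, so they span. Off $D_+$ the same holds for the lines meeting $D_-$. Now use Corollary \ref{cor:curves}(3).

(1) The group $H^3$ is dual to the space of sections of $\Omega^1(\log D)\otimes K_Y(2D)$. On a general line, $T(-\log D)$ is globally generated and $K_Y(2D)$ has negative degree, so these sections vanish.

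For $H^2$, let $\cV=\End_0E$. We first claim that $H^2(Y_0,\cV)=0$. This is clear for $Y_0=Q$. Otherwise the group is $H^2(Z,\cV)\oplus H^2(Z,\cV(-1))$, which is dual to $H^1(Z,\cV(-4))\oplus H^1(Z,\cV(-3))$. By the Penrose transform \cite{Hi}, these are the spaces of $\cV$-valued harmonic self-dual $2$-forms and of $\cV$-valued harmonic half-spinors on $(\HH^2\times S^2)/\Gamma$. The scalar and Weyl curvatures vanish, so such fields are parallel by the Weitzenb\"ock formulas. The local holonomy of $\HH^2\times S^2$ fixes no spinor, and among self-dual forms it fixes only multiples of the K\"ahler form. As $E$ is irreducible, $\cV$ has no parallel section. This proves the claim.

The vector fields coming from $\mathfrak{sl}(V')$ generate the sheaf spanned by $y\del_y$, $\del_m$ and $y^2\del_z$. So they give an injection $\cV\to T(-\log D_0)$. Its cokernel is filtered by two line bundles on $D_0$, of degrees $0$ and $-1$ on the rulings. A line bundle of degree at least $-1$ on the rulings has no $H^2$, and hence $H^2(Y_0,T(-\log D_0))=0$. The same remark, applied to the normal bundle of $D_-$, gives $H^2(Y_0,T(-\log D))=0$. The derived direct image of $T_Y(-\log D)$ on $Y_0$ is the subsheaf of fields tangent to the rulings over $P$. The quotient is a sum of trivial bundles on these rulings, so $H^2(Y,T(-\log D))=0$.

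Next, $H^1(D,T(-\log D)|_D)$ is the space of first order deformations of the pair $(C,\nu)$. It is filtered by $H^1(\cO_C)$, $H^1(\End_0\nu)$ and $H^1(T_C)$, which all vanish for the conifold. In the other cases, all these deformations come from deformations of $(Y,D)$:
\begin{itemize}
\item Moving $P$ gives all of $H^1(\cO_C)$, since $H^1(\cO(P))=0$.
\item Deforming the action on $V'$ gives the map $H^1(\Gamma,\mathfrak{sl}(V'))\to\bigoplus_\pm H^1(\Si_\pm,\End_0E)$, which is onto by the Hodge decomposition.
\item Deforming the action on $V$ gives the map $H^1(\Gamma,\mathfrak{sl}(V))\to\bigoplus_\pm H^1(\Si_\pm,T)$, which is onto by the Eichler--Shimura isomorphism.
\end{itemize}
Thus $H^2(Y,T(-\log D)(-D))=0$. Finally, $T(-\log D)(-D)|_D$ is an extension of a line bundle of degree $-1$ on the rulings by the pullback of $\nu$. Its $H^1$ is $H^1(C,\nu)=0$, and (1) follows.

(2) The chart $(z;c,d)$ sends $A$ to the rank one matrix obtained by adding $1/c$ to $b$. Its translates under $SL(V)\times SL(V')$ give holomorphic charts from $Y_0$, near $D$, to the completion of $K_C^{1/2}\otimes E$. In the coordinates $(z,m,\log y)$, the transition maps differ from the identity by $O(y^2)$. For instance, replacing $a/c$ by $b/d$ changes $z$ by $-1/cd$.

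These charts lift to the blow-up. At a point $z=0$ of $P$, the fiber coordinates of $\nu$ are $(zc,zd)$, and $y$ is replaced by $y/z$. So the transition maps keep their form, and the $\del_z$-component of the leading term acquires a factor $z^2$. The leading terms form a \v Cech cocycle of vector fields, homogeneous of degree $-2$. Patching the charts with a partition of unity on $D$ gives $\mu_W=h+O(r^{-3})$, where $h$ is a Dolbeault representative of this cocycle.

On each fiber of $\nu^\times$, the $\del_z$-component of $h$ represents the Bochner--Martinelli class $1/cd$ times a coefficient. These coefficients form a section of $\det\nu\otimes T_C$ with divisor $2P$. By Stokes' theorem, $\int e\wedge\psi$ is up to sign the limit of the integrals of $h\wedge\psi$ over the level sets of $r$, as $r\to0$. Now $\psi=O(r^2)$, and all components but $dz\otimes d\bar z$ are $O(r^3)$. So only this component contributes, and the Bochner--Martinelli formula gives \eqref{eq:source}.

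(4) The manifold $W$ contains $SL_2(\CC)/\Gamma$ as the complement of a divisor, so $\Gamma\to\pi_1W$ is onto. The map to $\Si$ shows that it is injective, and gives the claim about the ends. Since $K_{Y_0}=-3D_0$, Serre duality gives $2\chi(\cO_{Y_0})=\chi(\cO_{3D_0})$. On each of $D_\pm$, the sheaves $\cO$, $\cO(-D_0)$ and $\cO(-2D_0)$ have Euler characteristics $1-g$, $0$ and $1-g$. Blowing up does not change the Todd genus.
\end{proof}

To \emph{insert} a cap along a curve with normal bundle $\nu$ is to replace a tubular neighborhood of the curve by a large compact part of $W$. The result $X_W$ is almost complex. Cutting and pasting gives the relation
\begin{equation}\label{eq:bord}
[X_W]=[X]+[Y]-[\overline\nu]
\end{equation}
in the complex bordism group $MU_6(M)$.

\section{Integrability}

Fix $\delta=7/4$. We consider complete almost Hermitian manifolds of bounded geometry, with a weight $w>0$ such that $d\log w$ has all derivatives bounded. Inner products and adjoints are taken for the norm $\int|\varphi|^2w^{-2}$. We may also be given a family of forms $e_i\in\cA^2$, bounded with all derivatives. Their supports have bounded diameter and bounded overlap, and $w$ is comparable to $1$ on them. Put
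\[
\square=\delb\delb^*+\delb^*\delb+\sum_i\langle\,\cdot\,,e_i\rangle e_i \quad\text{on }\cA^2,
\qquad
\square=\delb\delb^*\quad\text{on }\cA^3 .
\]
We call the manifold \emph{gapped} if it is complex, the $e_i$ are closed, and $\square$ is bounded below on $L^2$ by a positive constant.

If $C$ is a smooth curve in a threefold $X$, with normal bundle $\nu$, then patching holomorphic charts identifies a neighborhood of $C$ with $\{r<1\}\subset\nu$ so that the Beltrami form is $\mu_X=O(r)$. Thus $X\setminus C$ has cylindrical ends.

\begin{lem}\label{models}
With weight $r^{-\delta}$ on the ends and no forms $e_i$, the following are gapped: the cylinder $\nu^\times$, every cap $W$, and the complement $X\setminus C$ of a smooth curve in a flexible threefold.
\end{lem}

\begin{proof}
On $\nu^\times$, let $\iota$ be contraction with the conjugate Euler field. In invariant frames, $\delb\iota+\iota\delb=\frac12(\del_{\log r}+i\del_\theta)$. Since $\delta\notin\Z$, the Fourier transform shows that this operator is invertible on weighted $L^2$. So the complex has a bounded contracting homotopy, and $\nu^\times$ is gapped.

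In the other two cases it follows that $\square$ is Fredholm \cite{LM}, and that forms in its kernel have all derivatives in $L^2$. Forms with this property locally on $Y$, or on $\Bl_CX$, give a fine resolution of the sheaf of holomorphic $L^2$ sections. Indeed, the usual inductive proof of the Dolbeault lemma applies, with the inverse just found replacing the Cauchy transform in the variable normal to the divisor.

On $Y$ this sheaf is $T(-\log D)(-2D)$. On $\Bl_CX$ it is $T(-\log D)(D)$, where $D$ is the exceptional divisor. The latter sheaf contains the pullback of $T_X$, with quotient a line bundle on $D$ of degree $-1$ on the rulings. So it has the same cohomology as $T_X$. In both cases harmonic forms of degrees $2$ and $3$ are exact, and hence zero.
\end{proof}

Let $|\cdot|_k$ be the uniform $C^{k,1/2}$ norm, and $\|\varphi\|_k=|\varphi/w|_k$. Let $\cN\in\cA^2$ be the Nijenhuis tensor.

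\begin{prop}\label{newton}
Let $(X_n,J_n)$ be compact almost Hermitian $6$-manifolds with weights $w\geq1$ and forms $e_i$ as above, all bounds being uniform in $n$. Assume the following.
\begin{enumerate}
\item Every sequence of base points has a subsequence along which the data converge smoothly to a gapped manifold of polynomial volume growth. The weights are rescaled if they tend to infinity.
\item There are forms $v_i\in\cA^1$ and numbers $\Theta_n\geq1$ such that, whenever all $|c_i|\leq1$,
\[
\Big\|\sum c_iv_i\Big\|_2\leq\Theta_n,\qquad \Big\|\sum c_i(\delb v_i-e_i)\Big\|_1=o(1).
\]
\item $\Theta_n^2\,(\sup w)\,\|\cN\|_2\to0$.
\end{enumerate}
Then for large $n$ there is a Beltrami form $\mu$ with $|\mu|_2=o(1)$ which defines a complex structure on $X_n$ with $H^2(T)=0$.
\end{prop}

\begin{proof}
First, $\square$ has an inverse $G$ with $\|G\varphi\|_{k+2}\leq C\|\varphi\|_k$ for $k=0,1$, uniformly in large $n$. If not, then by the Schauder estimates there are forms $\varphi_n$ with $\sup|\varphi_n|/w=1$ and $\|\square\varphi_n\|_0\to0$. Taking base points where the supremum is attained, we obtain a nonzero $\varphi$ on a gapped limit, with $\square\varphi=0$ and $\varphi/w$ bounded. Let $\rho$ be a smoothed distance from the base point. By polynomial growth $e^{-\kappa\rho}\varphi\in L^2$ for all $\kappa>0$, and
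\[
0=\mathrm{Re}\,\langle\square\varphi,e^{-2\kappa\rho}\varphi\rangle\geq(c-C\kappa)\,\|e^{-\kappa\rho}\varphi\|_{L^2}^2 .
\]
This is a contradiction for small $\kappa$.

For $F\in\cA^2$, put
\[
HF=\delb^*GF+\sum\langle GF,e_i\rangle v_i,\qquad \beta=\delb GF .
\]
Then $\|HF\|_2\leq C\Theta_n\|F\|_1$, and $\delb HF$ differs from $F-\delb^*\beta$ by $o(1)\|F\|_1$. The operator $\delb^2$ has order one, with coefficients linear in $\cN$ and $\nabla\cN$. Also $\delb e_i\to0$ uniformly, by (1). So applying $\delb$ to $\square GF=F$ gives $\|\square\beta-\delb F\|_0=o(1)\|F\|_1$. Hence
\begin{equation}\label{eq:H}
\|F-\delb HF\|_1\leq C\|\delb F\|_0+o(1)\|F\|_1 .
\end{equation}

The structure defined by $\mu$ is integrable when $F(\mu)=\cN+\delb\mu+q(\mu)$ vanishes. Here $q$ is a sum of terms $\mu*\nabla\mu$, $\mu*\mu$ and $\mu*\mu*\mu$, with bounded coefficients. The Jacobi identity for the fields $\bar\xi+\mu(\bar\xi)$ gives the Bianchi estimate
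\[
\|\delb F(\mu)\|_0\leq C|\mu|_2\,\|F(\mu)\|_1 .
\]
Set $\mu_0=0$ and $\mu_{k+1}=\mu_k-HF(\mu_k)$, and let $\eta=\Theta_n(\sup w)\|\cN\|_2$. As long as $|\mu_k|_2$ and $|\mu_{k+1}|_2$ are at most $C\eta$, these estimates give
\[
\|F(\mu_{k+1})\|_1\leq\big(o(1)+C\Theta_n\eta\big)\|F(\mu_k)\|_1\leq\tfrac12\|F(\mu_k)\|_1 .
\]
Summing the geometric series shows that the bound on $\mu_k$ persists. The limit $\mu$ has $F(\mu)=0$, and so defines a complex structure \cite{NW}.

The new Dolbeault operator $\delb_\mu$ differs from $\delb$ by $O(\eta)$. If $\delb_\mu F=0$, then $F-\delb_\mu HF$ is again closed, and by \eqref{eq:H} it has at most half the norm of $F$. Iterating shows that $F$ is exact.
\end{proof}

\begin{prop}\label{surgery}
Let $X$ be flexible, possibly disconnected, and let $C\subset X$ be a null smooth curve. Let $W$ be a two-ended cap, or a union of conifold caps, for the normal bundle of $C$. Then $X_W$ has a flexible complex structure, for a map to $M$ that is constant on $W$.
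\end{prop}

\begin{proof}
Shrink the ends of $W$ by a small factor $\la$, so that $\mu_W$ becomes
\[
\mu_W^\la=\la^2h+O(\la^3r^{-3})\qquad\text{on } r\geq r_0\la .
\]
On the neck $r_0\la\leq r\leq1$, use the cylindrical metric, a weight comparable to $r^{-\delta}$, and the Beltrami form
\[
\chi(r)\,\mu_W^\la+\big(1-\chi(r/2r_0\la)\big)\,\mu_X .
\]
As $\la\to0$, the pointed limits are those of Lemma \ref{models}. The Nijenhuis tensor is supported on the neck, where it is $O(\la^2/r)$. So $\|\cN\|_2=O(\la^2)$, while $\sup w=O(\la^{-\delta})$. Proposition \ref{newton} applies, with no forms $e_i$ and with $\Theta_n=1$.

It remains to show that all points are good. Each point of $X\setminus C$ lies on very free null curves that miss $C$, and these persist under small changes of the complex structure. So for any fixed $r_1>0$ and all small $\la$, the points outside $\{r<r_1\}$ are good.

For $r_1$ small and $r_2$ large, the structure on $\{r_2\la\leq r\leq r_1\}$ is uniformly $C^2$-close to that of $\nu^\times$. The outer side of each level set of $r$ is then pseudoconcave, because of the directions tangent to the fibers of $\nu$. The good points form an open set, so Corollary \ref{cor:curves}(2) shows that the infimum of the levels beyond which all points are good is at most $r_2\la$.

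What is left is a fixed compact subset of $W$. By Proposition \ref{caps}(3), each of its points lies on a rational curve in $Y$ which meets $D$ transversally, away from the exceptional divisors. Remove small discs around the intersection points. The remaining bordered curve persists, through any nearby point, under small changes of the complex structure, since a Cauchy--Riemann operator without boundary conditions is onto. Its boundary circles bound smooth discs in the ends of $W$, where the points are already known to be good. Corollary \ref{cor:curves}(1) and compactness finish the proof.
\end{proof}

\section{Surface Bundles}

Let $\cZ$ be the open set of planes $\cK\subset\CC^4$ with $\cK\cap\overline\cK=0$. These are the $(0,1)$-spaces of the complex structures on $\RR^4$. Let $\Si$ be a curve of genus $g\geq2$. A holomorphic map $f:\Si\to\cZ$ gives bundles $\cK\subset\cO^4$ and $\nu=\cO^4/\cK$. It identifies $\RR^4\times\Si$ with the total space $\nu$, which we call the \emph{flat model}. We say that $f$ is \emph{admissible} if $\nu$ is stable of degree $2d$ with $d>6g$, and $H^1(\cK^*\otimes T_\Si)=0$.

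Let $f$ be admissible, put $\cL=\det\nu\otimes T_\Si$, and choose a square root of $\cL$. Let $\sigma$ be a section of this square root with simple zeros. By the theorem of Narasimhan and Seshadri \cite{NS}, $\nu$ is a line bundle tensored with an irreducible flat $SU(2)$-bundle. So $\nu$ has a one-ended cap with $s=\sigma^2$, and a Hermitian metric of positive curvature, which we use from now on. Translation by a section $u\in H^0(\nu)$ moves the zero section to the graph $C_u$, and carries $r$, $h$ and $e$ along. We call the pair $(u,\sigma)$ an \emph{atom}.

The group $\RR^4$ acts holomorphically on the flat model. On forms $e^{i\xi\cdot x}\varphi(z)$, the Dolbeault complex of $T$ becomes the Dolbeault complex on $\Si$ of the complex of bundles
\begin{equation}\label{eq:koszul}
\nu\oplus T_\Si\longrightarrow\cK^*\otimes(\nu\oplus T_\Si)\longrightarrow\det\nu\otimes(\nu\oplus T_\Si).
\end{equation}
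The differential is the wedge product with $i\xi|_\cK$, plus a term induced by $df:T_\Si\to\cK^*\otimes\nu$. For real $\xi\neq0$ the section $\xi|_\cK$ has no zeros. So \eqref{eq:koszul} is an extension of two Koszul complexes, and is exact.

The last two terms of \eqref{eq:koszul} have no $H^1$; for $\cK^*\otimes\nu$ this holds because it is a quotient of $\nu^4$. So at $\xi=0$ there is no cohomology in degree $3$, and the cohomology $\cH$ in degree $2$ is a quotient of $H^0(\det\nu\otimes(\nu\oplus T_\Si))$.

\begin{lem}\label{span}
The integrals over $\RR^4$ of the forms $e$, taken over all atoms, span $\cH$.
\end{lem}

\begin{proof}
By Serre duality on $\Si$, a linear form on $\cH$ is given by an invariant closed $(0,1)$-form $\psi$ with values in $K_\nu\otimes\Omega^1$. Its value on a section $\tau$ of $\det\nu\otimes(\nu\oplus T_\Si)$ is a fixed multiple of $\int_{C_0}\langle\tau,\psi\rangle$. By \eqref{eq:source}, its value on an atom is $I(u,\sigma^2)$, where
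\[
I(u,s)=\int_{C_u}\langle s,\psi\rangle .
\]
Suppose this vanishes for all atoms. A line bundle of degree at least $2g+1$ is normally generated \cite{Mu}, so the squares $\sigma^2$ span $H^0(\cL)$, and $I$ vanishes identically. Taking $u=0$ shows that $\psi$ annihilates $H^0(\det\nu\otimes T_\Si)$.

In local coordinates $(z,v)$ on $\nu$, write the $d\bar z$-component of $\psi$ as $\alpha\,dz+\beta\cdot dv$. The complex linear part of the derivative of $I$ at $u=0$ is
\[
\int_\Si s\,\big(u\cdot\del_v\alpha+\beta\cdot u'\big)\,dz\wedge d\bar z .
\]
Sum this over a tensor $\sum s_j\otimes u_j$ with $\sum s_ju_j=0$. The first term cancels, so $\psi$ annihilates the section $\sum s_j\,du_j$ of $\det\nu\otimes\nu$.

Every section has this form provided that $H^1(\Si\times\Si,(\cL\boxtimes\nu)(-2\Delta))=0$, where $\Delta$ is the diagonal. Let $\cL_1$ be very ample of degree $2g+1$. Then $(\cL_1\boxtimes\cL_1)(-\Delta)$ is globally generated, and both $\cL$ and $\nu$ have slope greater than $2\deg\cL_1+2g-2=6g$. So the group vanishes by Kodaira's theorem, with coefficients in a flat unitary bundle. Thus $\psi$ annihilates $\cH$.
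\end{proof}

Choose finitely many atoms that span $\cH$. Replace each by its translates by $0,a,2a,3a,4a$, for a large $a\in\RR^4$, with $h$ multiplied by $1,-4,6,-4,1$ respectively. Then translate these groups apart, so that all the tubes $\{r\leq1\}$ are disjoint. We call the result a \emph{cluster}. In the product metric of $\RR^4\times\Si$, each $h$ is $O(|x|^{-1})$, and each derivative in $x$ gains a factor $|x|^{-1}$. So the sum of the forms $h$ over a cluster is $O(|x|^{-5})$, with all derivatives. Spanning is an open condition, so a cluster extends to a smooth family of clusters for all nearby $(\Si,f)$.

\begin{lem}\label{gap}
Place translates of finitely many clusters in the flat model, with disjoint tubes, so that every ball of some fixed radius in $\RR^4$ contains a cluster. Remove their curves. Use the cylindrical metric and a weight comparable to $r^{-\delta}$ in the tubes, and the product metric and the weight $1$ elsewhere. With the forms $e_i$ of the atoms, this manifold is gapped.
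\end{lem}

\begin{proof}
We first treat the flat model itself, with the product metric, the weight $1$, and the same $e_i$. Take Fourier transforms in $x$. The Laplacian at frequency $\xi$ is invertible for $\xi\neq0$, uniformly for large $\xi$ by ellipticity. In degree $3$ it is invertible at $\xi=0$ too, which gives the gap there.

In degree $2$, suppose $\|\varphi_n\|_{L^2}=1$ and $\langle\square\varphi_n,\varphi_n\rangle\to0$. Then the Fourier transforms concentrate at $\xi=0$ and approach the harmonic space $\cH$. So up to an error tending to zero in $L^2$, the form $\varphi_n$ is a function $\RR^4\to\cH$ whose gradient tends to zero in $L^2$. Apply the Poincar\'e inequality on balls of fixed radius which cover $\RR^4$ and each contain a cluster. The functionals $\langle\cdot,e_i\rangle$ of a cluster separate the points of $\cH$, and $\sum|\langle\varphi_n,e_i\rangle|^2\to0$. Hence $\varphi_n\to0$, a contradiction.

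Now remove the curves. Let $\varphi$ be a closed form of degree $2$ or $3$, with all derivatives in $L^2$. We claim that
\begin{equation}\label{eq:solve}
\varphi=\delb\mu+\sum c_ie_i,\qquad \|\mu\|_{L^2}+\|c\|_{\ell^2}\leq C\|\varphi\|_{W^{k,2}},
\end{equation}
for some fixed $k$, with $c=0$ in degree $3$.

Each curve has a neighborhood, inside its tube, which is a union of two Stein open sets. There $H^2(T)=H^3(T)=0$. By the resolution in the proof of Lemma \ref{models}, $\varphi$ has a weighted primitive on this neighborhood. The open mapping theorem bounds any fixed number of its derivatives on a smaller neighborhood. The bound is uniform, since all the tubes are translates of one another. Subtracting $\delb$ of cutoffs of these primitives, we may assume that $\varphi$ vanishes near the curves.

The gap on the flat model then solves \eqref{eq:solve}, with Sobolev bounds in the product metric. A form of degree $1$ or $2$ that is bounded in the product metric is at most $Cr^{-1}$ in the cylindrical one. Since $\delta>1$, the solution lies in weighted $L^2$, and the claim follows.

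Finally, let $\varphi$ lie in the spectral subspace of $\square$ for an interval $[0,\eta]$. All its Sobolev norms are bounded by its $L^2$ norm. If $\varphi$ is closed, pairing \eqref{eq:solve} with $\varphi$ gives $\|\varphi\|_{L^2}^2\leq C\sqrt\eta\,\|\varphi\|_{L^2}^2$, so $\varphi=0$ for small $\eta$. This settles degree $3$. Since $\delb$ commutes with $\square$, every such $\varphi$ of degree $2$ is then closed, and so is zero too.
\end{proof}

An \emph{admissible bundle} is a smooth bundle $X\to B$ of compact Riemann surfaces, over a closed connected parallelized $4$-manifold, with a smooth map $f:X\to\cZ$ that is holomorphic and admissible on each fiber. After choosing a connection, $f$ defines a complex structure on the horizontal spaces, and hence an almost complex structure $J$ on $X$.

\begin{thm}\label{bundles}
Let $X$ be an admissible bundle with a map to $M$. Then one-ended caps can be inserted along disjoint surfaces, each isotopic to a fiber, so that the result has a flexible complex structure. The number of caps can be taken arbitrarily large.
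\end{thm}

\begin{proof}
Cover $B$ by finitely many compact sets, over each of which there is a smooth family of clusters. Choose $\rho$ so that all their tubes lie in $\{|x|<\rho\}$. Multiply lengths in $B$ by $1/\epsilon$. As $\epsilon\to0$, in normal coordinates about any point $b\in B$, the structure $J$ converges smoothly to the flat model of $f_b$, uniformly in $b$.

Choose a maximal $10\rho$-separated set $\{b_\alpha\}$ in the rescaled base. Change $J$ by $o(1)$ so that it equals the flat model over the ball of radius $\rho$ about each $b_\alpha$, and place a cluster there. For each $\alpha$, take the sum of the forms $h$ of this cluster, and cut it off at distance $R$ from $b_\alpha$. Let $\Phi$ be the sum over $\alpha$ of the components in $\cA^1$ of these forms.

Because of the decay $O(|x|^{-5})$, the form $\Phi$ is bounded outside the tubes, with all derivatives, independently of $R$ once $\epsilon$ is small. In the $i$th tube $\Phi=h_i+b_i$, where $b_i$ is smooth across the curve and similarly bounded. In particular $b_i=O(r^{-1})$ in the cylindrical metric. The cutoffs contribute $O(R^{-2})$ to $\delb\Phi$, and the remaining error tends to zero with $\epsilon$. Given a small $\la$, we choose $R$ and then $\epsilon$ so that $\delb\Phi$ and the Nijenhuis tensor of $J$ are $O(\la^3)$ in $C^3$.

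Insert the caps, shrunk by $\la$. Outside the tubes use the Beltrami form $\la^2\Phi$, and on the $i$th neck use
\[
\la^2h_i+\chi(r)\big(\mu_W^\la-\la^2h_i\big)+\big(1-\chi(r/2r_0\la)\big)\la^2b_i .
\]
The metric and the weight are as in Proposition \ref{surgery} and Lemma \ref{gap}. The Nijenhuis tensor is $O(\la^4r^{-3}+\la^3)$ on the necks, $O(\la^3)$ outside, and zero on the inner parts of the caps. So
\[
\|\cN\|_2=O(\la^{1+\delta}).
\]
As $\la\to0$, each pointed limit is a cap, a cylinder, or a manifold as in Lemma \ref{gap}. All of these are gapped and have polynomial growth.

To construct $v_i$, extend the radial field $r\del_r$ over $W$. The Lie derivative of the complex structure of $W$ along this field is a closed form in $\cA^1$. By homogeneity, a constant multiple $k_W$ of it equals $h+O(r^{-3})$ on the end. Let $v_i$ be $\la^{-2}\chi(r)k_W$ on the $i$th shrunken cap. We project $v_i$ and $e_i$ to forms of the right type for the glued structure.

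On the neck $v_i=O(r^{-2})$, so we can take $\Theta=C\la^{\delta-2}$. On the support of $v_i$, the glued structure differs from that of $W$ by $O(\la^2r^{-1})$. Hence $\delb v_i-e_i=O(\la^2r^{-3}+\la)$, which has weighted norm $O(\la^{\delta-1})$. Finally,
\[
\Theta^2\,(\sup w)\,\|\cN\|_2=O(\la^{2\delta-3})=O(\la^{1/2}).
\]
Proposition \ref{newton} now gives a complex structure with $H^2(T)=0$.

The map $W\to\Si$ is homotopic on the end to the projection of $\nu$, since $\Si$ is aspherical. So the new manifold maps to $X$, and hence to $M$. We check that its points are good. By Proposition \ref{caps}(3), this holds for small $\la$ on any fixed compact subset of $Y_0\setminus D_+$ in each cap. The last paragraph of the proof of Proposition \ref{surgery} then shows that it holds on any fixed compact subset of each $W$.

Since $\nu$ has positive curvature, the inner side of each level set of $r$ is pseudoconcave, in the horizontal direction. So Corollary \ref{cor:curves}(2) spreads the good points outward through each tube. Outside the tubes the structure is close to the flat model. The same argument therefore continues along the level sets of $r$ up to any fixed value, since the other tubes that they meet are already good. These sublevel sets cover the manifold.
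\end{proof}

We now show that there are enough admissible bundles. Write $MU_6(M)=MU_6\oplus\widetilde{MU}_6(M)$, and recall that $\widetilde{MU}_2(M)=H_2(M;\Z)$. Let $x_4\in MU_4$ be the class of the blow-up of $\PP^2$ at a point, minus the class of $\PP^2$.

\begin{prop}\label{realize}
Every element of $\widetilde{MU}_6(M)$ has the form $[X]+\beta\cdot x_4$. Here $\beta\in H_2(M;\Z)$, and $[X]$ is the reduced class of an admissible bundle whose fibers are null-homologous in $M$.
\end{prop}

\begin{proof}
Let $MTSO(2)$ be the Thom spectrum of the negative of the universal line bundle. The natural map $\Si^2MTSO(2)\to MU$ is injective on homology and is onto in degrees below $4$. In degree $4$ its cokernel is $\Z$, detected by the tangential class $c_2$. Since $c_2(x_4)=1$, the map
\[
\Si^2MTSO(2)\vee S^4\longrightarrow MU
\]
has $5$-connected cofiber. As $M$ is connected, this map is onto on the sixth reduced homology of $M$. So modulo classes $\beta\cdot x_4$, our element comes from $\pi_4(MTSO(2)\wedge M_+)$.

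Consider the moduli space of connected oriented surfaces with one parametrized boundary circle and with a map to $M$ that is constant on the boundary and onto on $\pi_1$. Stabilize it by adding trivial handles. By \cite[Theorem 1.5]{GRW}, applied in dimension two to the structure $BSO(2)\times M$, the stabilized space has an acyclic map to $\Omega^\infty(MTSO(2)\wedge M_+)$. After capping the boundary with a disc, this is the Pontryagin--Thom map \cite{GMTW}.

An acyclic map is an isomorphism on framed bordism. So our element of $\pi_4$ is represented by a bundle $X\to B$ of closed surfaces of genus $g\geq4$, over a connected stably framed $4$-manifold, with a map $X\to M$. The bundle contains a trivial disc bundle on which this map is constant. Since $\pi_4^s=0$, we may work in any component of the moduli space, and we choose one in which the fibers are null-homologous. For the same reason we may sum $B$ with copies of $S^2\times S^2$ and $S^1\times S^3$ until its Euler characteristic is zero. The stable framing then comes from a parallelization.

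Choose complex structures on the fibers, and let $p$ be the center of the disc. For $d$ large, the spaces $H^0(\cO(dp))$ form a vector bundle over $B$. It maps onto the line bundle $\cO(dp)|_p$, which is trivial. So there is a smooth family of meromorphic functions, each having a pole of order exactly $d$ at $p$ and no other pole. Compose them with the standard twistor conic $\PP^1\to\cZ$. We get a map $f:X\to\cZ$ for which $\nu$ and $\cK^*$ are both $\cO(dp)^2$ on each fiber. This map is null-homotopic outside the disc bundle, so the structure it defines has the same reduced bordism class as the one given by the framing.

It remains to make $\nu$ stable. Near $f$, the fiberwise holomorphic maps to $\cZ$ form a manifold submersing onto $B$, because $H^1(\cK^*\otimes\nu)=0$. The conditions $H^1(\nu)=0$ and $H^1(\cK^*\otimes T_\Si)=0$ are open. A line subbundle $\cL'\subset\nu$ of degree $d'\geq d$ is the same as a lift of $f$ to the variety of flags $\cK\subset\cK'\subset\CC^4$. The pullback of the tangent bundle of this variety is an extension of a quotient of $(\nu/\cL')^4$ by a quotient of $(\cL')^4$, so it has no $H^1$. The lifts therefore form a manifold, whose complex dimension over a point of $B$ exceeds that of the space of maps by
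\[
\chi(\Hom(\cL',\nu/\cL'))=2d-2d'+1-g\leq-3 .
\]
Since $B$ has real dimension $4$, a general small perturbation of $f$ has no such lift on any fiber.
\end{proof}

\section{Complex Structures on Blow-ups}

We need one fact about smooth blow-ups. Recall that homotopic embeddings of a closed surface in a $6$-manifold are isotopic. Also, a complex structure on the normal bundle of a connected surface is determined up to homotopy by its degree.

\begin{lem}\label{handle}
Let $\La'$ be obtained from a connected surface $\La$ in a $6$-manifold $X$ by adding a trivial handle inside a ball, keeping the normal degree. Then $\Bl_{\La'}X\cong\Bl_\La X\,\#\,(S^3\times S^3)$.
\end{lem}

\begin{proof}
The pair $(X,\La')$ is the connected sum of $(X,\La)$ with $(S^6,T^2)$, where the torus has normal degree zero. So $\Bl_{\La'}X$ is obtained by removing a neighborhood of an exceptional sphere from each of $\Bl_\La X$ and $\Bl_{T^2}S^6$, and gluing. Doing this with $\Bl_{S^2}S^6$ instead returns $\Bl_\La X$.

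The manifolds $\Bl_{T^2}S^6$ and $\Bl_{S^2}S^6\,\#\,(S^3\times S^3)$ are simply connected, with torsion-free homology and $b_3=2$. In both, $H^2$ is generated by the exceptional class, which reduces to $w_2$, and the cubic form and $p_1$ vanish. By \cite{Wa,Ju} there is an oriented diffeomorphism between them preserving the exceptional class. After an isotopy it matches the exceptional spheres. Since $\pi_2SO(4)=0$, it can be made to match their neighborhoods as well.
\end{proof}

\begin{thm}\label{main}
For a closed connected oriented $6$-manifold $M$, the following are equivalent.
\begin{enumerate}
\item $M$ admits an almost complex structure.
\item There are connected surfaces $\La_1\subset M$ and $\La_2\subset\Bl_{\La_1}M$, with complex normal bundles, such that $\Bl_{\La_2}\Bl_{\La_1}M$ admits a complex structure.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (2). The blow-down map has degree one, so it pushes the Wu class $v_2=w_2$ forward to $w_2(M)$. The pushforward of $c_1$ is then an integral lift of $w_2(M)$, and $M$ is almost complex \cite{Wa}.

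Now assume (1). We track the clas in $MU_6(M)$ through the construction. If a stably complex $6$-manifold maps to $M$ through a connected surface $S$, its reduced class is $[S]$ times the class of a regular fiber. So by \eqref{eq:bord}, inserting caps along null-homologous curves does not change the reduced class. Similarly, blowing up $\La$ adds $[\La]\cdot x_4$ to the reduced class, and it preserves the Todd genus.

\smallskip
\em{Step 1: a flexible threefold.} \upshape By Proposition \ref{realize} and Theorem \ref{bundles}, there is a connected flexible threefold $X$ with reduced class $[M]-\beta\cdot x_4$, for some $\beta\in H_2(M;\Z)$. In particular $X\to M$ has degree one, and so is onto on $\pi_1$ and on homology. By \eqref{eq:bord} and Proposition \ref{caps}(4), each cap changes the Todd genus by $1-g$. We may therefore assume that $\Td(X)<\Td(M)$.

\smallskip
\emph{Step 2: the fundamental group and the Todd genus.} The kernel of $\pi_1X\to\pi_1M$ is normally generated by finitely many loops. Choose a two-ended cap $W$ of large genus, and a map $\Si_+\to X$ which factors through the wedge of these loops and is onto its fundamental group. By Proposition \ref{runge}, we can replace this map by a null holomorphic embedding, with normal bundle as positive as we like. Embed $\Si_-$ in $\PP^3$ in the same way.

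By Corollary \ref{cor:curves}(4), after blowing up a null curve in each of $X$ and $\PP^3$, the normal bundles are those required by $W$. Insert $W$, using Proposition \ref{surgery}. The result is connected and flexible, and has the same reduced class. By van Kampen's theorem its fundamental group is $\pi_1M$. By \eqref{eq:bord} its Todd genus is
\[
\Td(X)+\Td(\PP^3)+(2-2g)-2(1-g)=\Td(X)+1 .
\]
Repeating the operation with trivial loops, we may assume that
\[
\pi_1X\cong\pi_1M\qquad\text{and}\qquad\Td(X)=\Td(M).
\]

\smallskip
\emph{Step 3: the second homotopy group.} The map $X\to M$ has degree one and is an isomorphism on $\pi_1$. So it is onto on $\pi_2$, by Poincar\'e duality with coefficients in $\Z[\pi_1M]$. The kernel on $\pi_2$ is a finitely generated module, being a quotient of the lowest relative homology group of a finite pair.

Choose the charts in the proof of Proposition \ref{runge} so that their teeth are embedded very free curves, and apply the proposition to generators of this kernel. Include with the resulting curves one tooth from each chart used. After a small deformation, we have disjoint embedded very free null rational curves $C_1,\dots,C_k$ which generate the kernel.

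Apply Corollary \ref{cor:curves}(4) to their union, with $\nu=\cO(-1)^2$. Take $\La$ to be onto on $\pi_1$ and to represent $\beta$ in $M$. Then $\Bl_\La X$ is flexible and has the same reduced class as $M$. The preimage of $\La$ in the universal cover is connected. So the kernel of $\pi_2\Bl_\La X\to\pi_2X$ is infinite cyclic, generated by an exceptional sphere $\ell$ with $c_1(\ell)=1$.

The kernel of $\pi_2\Bl_\La X\to\pi_2M$ is generated by $\ell$ and the strict transforms of the $C_j$, on which $c_1$ vanishes. Insert conifold caps along these strict transforms. Topologically this is surgery on $2$-spheres, which kills the submodule they generate and preserves $\pi_1$. By Proposition \ref{surgery} we obtain a flexible threefold $X^+$. It has the same fundamental group, reduced class and Todd genus as $M$, and $c_1$ gives an isomorphism
\begin{equation}\label{eq:pi2}
\pi_2X^+\cong\pi_2M\oplus\Z .
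\end{equation}

\smallskip
\emph{Step 4: comparison with a blow-up of $M$.} Let $\La_1\subset M$ be a connected null-homologous surface which is onto on $\pi_1$. Its normal bundle is trivial, so it has a complex structure $\nu$ of any even degree $n$. Near $\La_1$, the stable complex structure of $M$ is homotopic to the sum of $\nu$ and a stable complex structure of degree $-n$ on $T\La_1$. Blowing up the fibers of $\nu$ then gives a stable complex structure on $\widehat M=\Bl_{\La_1}M$.

The manifold $\widehat M$ has the reduced class and the Todd genus of $M$, and
\[
c_1^3(\widehat M)=c_1^3(M)+n .
\]
Changing the stable structure on the top cell changes $c_3$ by any even integer. The numbers $c_1^3$ and $c_3$ are always even, and together with $\Td$ they detect $MU_6$. So we can arrange that $[\widehat M]=[X^+]$ in $MU_6(M)$. As in Step 3, $c_1$ gives an isomorphism $\pi_2\widehat M\cong\pi_2M\oplus\Z$.

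Let $M_{(2)}$ be the second Postnikov stage of $M$. By \eqref{eq:pi2}, and since $\pi_3BU=0$, the maps from $X^+$ and from $\widehat M$ to $M_{(2)}\times BU$ are $3$-connected. They are also bordant. Kreck's theorem \cite[Theorem 2]{Kr} states that closed $6$-manifolds with bordant $3$-connected normal structures, in the same fibration over $BO$, are stably diffeomorphic. So for some $a$ and $b$,
\[
X^+\,\#\,a(S^3\times S^3)\ \cong\ \widehat M\,\#\,b(S^3\times S^3).
\]

\smallskip
\emph{Step 5: removing the stabilization.} Apply Proposition \ref{runge} to a constant map from a curve of genus $a$. This gives an embedded holomorphic curve $C\subset X^+$ whose inclusion factors up to homotopy through $S^2$. So $C$ is isotopic to a sphere $S$ with $a$ trivial handles. Under the diffeomorphism of Step 4, $S$ is isotopic to a sphere $S'$ in $\widehat M$, since the summands $S^3\times S^3$ do not affect $\pi_2$. Let $\La_2$ be $S'$ with $b$ trivial handles. Give all these surfaces the normal degree of $C$. By Lemma \ref{handle},
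\[
\Bl_CX^+\ \cong\ \Bl_S\big(X^+\,\#\,a(S^3\times S^3)\big)\ \cong\ \Bl_{S'}\big(\widehat M\,\#\,b(S^3\times S^3)\big)\ \cong\ \Bl_{\La_2}\widehat M .
\]
The left side is a complex manifold.
\end{proof}

Since blowing up preserves the fundamental group, we obtain the following.

\begin{cor}
Every closed connected almost complex $6$-manifold $M$ receives a map of degree one from a compact complex threefold $X$ which is an isomorphism on fundamental groups. In particular, $H^*(M;\Z)$ is a subring and an additive direct summand of $H^*(X;\Z)$, and $X$ and $M$ define the same class in $H_6(\pi_1M;\Z)$.
\end{cor}

For example, $M$ may be any closed almost complex real hyperbolic $6$-manifold. No compact K\"ahler manifold maps to such an $M$ with nonzero degree, by the theory of harmonic maps \cite{CT}. So this restriction has no extension to general Hermitian threefolds.

It remains to decide whether the blow-ups can be omitted. The threefolds constructed here always contain rational curves on which $c_1$ is positive, so a manifold with $\pi_2=0$ or $c_1=0$ would require a different method.

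\end{document}
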